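\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\B}{\{0,1\}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dcc}{D^{\mathrm{cc}}}
\newcommand{\ddt}{D^{\mathrm{dt}}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\ask}{\mathrm{ask}}
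\newcommand{\cost}{\mathrm{cost}}
\newcommand{\price}{\mathrm{price}}
\newcommand{\rt}{\mathrm{root}}

\title{Deterministic Lifting with Inner Functions of\\ Large Information Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Manor and Meir proved a lifting theorem for every inner function whose discrepancy under a product distribution is inverse polynomial in the input length~$n$ of the outer problem. We strengthen the deterministic part of their theorem in two ways.

First, we prove that $\dcc(\cS\circ g^n)=\Omega(\ddt(\cS)\cdot\IC_0(g))$ for every search problem~$\cS$ and every~$g$ whose zero-error information complexity $\IC_0(g)$ is at least $c\log n$. This establishes the deterministic analogue of a conjecture of Chattopadhyay, Filmus, Koroth, Meir and Pitassi. Second, we show that inverse \emph{logarithmic} discrepancy suffices, provided that it scales with the measure of one side of the rectangle. The same argument gives deterministic lifting for the index function on $O(\log n)$ bits.
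\end{abstract}

\section{Introduction}

A direct-sum theorem for a two-party function~$g$ says that solving $n$ instances of~$g$ takes about $n$ times as much communication as solving one. A lifting theorem asks for much more. Let $\cS\subseteq\B^n\times\mathcal{O}$ be a search problem and let $g:\cX\times\cY\to\B$. In the composed problem $\cS\circ g^n$, Alice holds $x\in\cX^n$, Bob holds $y\in\cY^n$, and they must solve~$\cS$ on the string $g^n(x,y)=(g(x_1,y_1),\dots,g(x_n,y_n))$. They can run a decision tree for~$\cS$ and answer its queries with a protocol for~$g$, so
\[
\dcc(\cS\circ g^n)\le \ddt(\cS)\cdot\dcc(g).
\]
Here $\dcc$ and $\ddt$ denote deterministic communication and query complexity. A deterministic lifting theorem is a converse of this inequality. We study which inner functions~$g$ admit a converse that holds for all~$\cS$.

\paragraph{Previous work.}
Raz and McKenzie~\cite{RM99} (see also~\cite{GPW15}) proved lifting for the index function $\Ind_m:[m]\times\B^m\to\B$, given by $\Ind_m(u,v)=v_u$, with $m$ polynomial in~$n$. Lovett et al.~\cite{LMMPZ22} reduced $m$ to nearly linear. Lifting was extended to the inner product~\cite{CKLM17,WYY17}, to functions with a hitting property~\cite{CKLM17}, and to functions of exponentially small discrepancy~\cite{CFKMP19}. Our starting point is the generalization of the last result by Manor and Meir~\cite{MM24}. For a distribution~$\mu$ on $\cX\times\cY$ and a rectangle~$R$, let
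\[
\disc_{\mu,R}(g)=\Big|\sum_{(u,v)\in R}\mu(u,v)(-1)^{g(u,v)}\Big|,
\qquad
\Delta_\mu(g)=\log\frac{1}{\max_R\disc_{\mu,R}(g)} .
\]

\begin{theorem}[\cite{MM24}, deterministic part]\label{thm:mm}
There is a constant~$c$ such that if $\Delta_\mu(g)\ge c\log n$ for a product distribution~$\mu$, then $\dcc(\cS\circ g^n)=\Omega(\ddt(\cS)\cdot\Delta_\mu(g))$ for every search problem~$\cS$ on $\B^n$.
\end{theorem}

For arbitrary inner functions, Iyer~\cite{I25} proved a bound with polynomial losses when the outer problem is a total Boolean function.

\paragraph{Beyond product discrepancy.}
Theorem~\ref{thm:mm} leaves two questions. The first is how general~$g$ can be. Chattopadhyay et al.~\cite{CFKMP19} conjectured, in the randomized setting, that every function of information complexity at least $c\log n$ lifts. They proposed non-product discrepancy and the corruption bound as intermediate goals. Sawettamalya~\cite{S26} recently proved a bound of this type with total influence in place of query complexity. The second question, raised in~\cite{MM24}, is whether the threshold $c\log n$ can be lowered. A well-known special case is whether the index function lifts when $m$ is polylogarithmic in~$n$ (see~\cite{BK23}).

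\paragraph{Our results.}
We address both questions in the deterministic setting. Let $\IC_0(g)$ be the internal information needed to compute~$g$ without error, under the worst input distribution (see Section~\ref{sec:ic}).

\begin{theorem}[Main theorem]\label{thm:main}
There is a constant~$c$ such that for every search problem~$\cS$ on $\B^n$ and every $g:\cX\times\cY\to\B$ with $\IC_0(g)\ge c\log n$,
\[
\dcc(\cS\circ g^n)=\Omega\big(\ddt(\cS)\cdot\IC_0(g)\big).
\]
\end{theorem}

Zero-error information complexity is at least bounded-error information complexity, which is $\Omega(\Delta_\mu(g))-O(1)$ for \emph{every} distribution~$\mu$~\cite{BW12} and similarly dominates the corruption bound~\cite{KLLRX15}. Hence Theorem~\ref{thm:main} contains Theorem~\ref{thm:mm}. It also gives the deterministic versions of the conjecture of~\cite{CFKMP19} and of both intermediate goals.

Our second result lowers the threshold.

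\begin{theorem}\label{thm:disc}
There is a constant~$c$ such that the following holds. Let $0<\varepsilon\le 1/(c\log n)$, let $\mu=\mu_X\times\mu_Y$, and suppose that every rectangle $A\times B$ satisfies
\[
\disc_{\mu,A\times B}(g)\le\varepsilon\cdot\mu_Y(B)+(\varepsilon/n)^c .
\]
Then $\dcc(\cS\circ g^n)=\Omega\big(\ddt(\cS)\cdot\log\frac{1}{\varepsilon\log n}\big)$ for every search problem~$\cS$ on $\B^n$.
\end{theorem}

Theorem~\ref{thm:mm} is the case in which the term $\varepsilon\cdot\mu_Y(B)$ is not used. For the index function the proof gives a sharper threshold.

\begin{theorem}\label{thm:ind}
There is a constant~$c$ such that for every $m\ge c\log n$ and every search problem~$\cS$ on $\B^n$,
\[
\dcc(\cS\circ\Ind_m^n)=\Omega\Big(\ddt(\cS)\cdot\log\frac{m}{\log n}\Big).
\]
\end{theorem}

Once $m\ge c(\log n)^{1.01}$, this matches the upper bound $O(\ddt(\cS)\log m)$. Thus tight lifting holds for an inner function whose communication complexity is $O(\log\log n)$.

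\begin{remark}
One cannot replace $\IC_0(g)$ by $\dcc(g)$ in Theorem~\ref{thm:main}. Loff and Mukhopadhyay~\cite{LM19} found a partial function of query complexity $\Omega(n)$ whose composition with $b$-bit equality has communication complexity $O(b)$.
\end{remark}

\begin{remark}
We do not improve the randomized part of~\cite{MM24}. We also do not obtain lifting with inner functions of constant size: in all three theorems, Bob's input to~$g$ has $\Omega(\log n)$ bits. For $m\le\log n-\omega(1)$, Beame and Koroth~\cite{BK23} showed that the index function lacks the disperser property used by earlier proofs.
\end{remark}

\subsection{Our techniques}

\paragraph{Eliminating one coordinate at a time.}
Earlier simulations follow the protocol while keeping a rectangle that is dense on all unqueried coordinates. We instead process the whole protocol once for each coordinate. At level~$i$, Bob knows $y_1,\dots,y_i$ and $x_{i+1},\dots,x_n$. He plays the protocol against Alice, and he may query the input bits $z_{i+1},\dots,z_n$ of~$\cS$. Level~$n$ is the original protocol, and level~$0$ yields a decision tree. This division of the inputs is the one used in direct-sum proofs for information complexity~\cite{BBCR10}.

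\paragraph{The main lemma.}
We measure a randomized strategy of Bob by a weighted sum of $L^r$ norms, in which each query multiplies the weight by a factor~$K$. The goal is to show that this quantity barely grows from one level to the next. The difficulty is that queries are answered adversarially, whereas information bounds hold only on average. We use the minimax theorem to replace the norms by costs on the leaves. Once the costs are fixed, Bob may pick his cheapest move, and an average suffices to bound a minimum. This reduces lifting to an inequality about a single copy of~$g$, which we call \emph{resilience}.

\paragraph{Proving resilience.}
A violation of resilience yields a protocol for one copy of~$g$ in which almost every input on which much has been learned has a certificate for its value. We detect these inputs with a variant of the information odometer of Braverman and Weinstein~\cite{BW15}, and we check the certificate with Braverman's protocol for equality~\cite{B12}. The resulting protocol contradicts the value of $\IC_0(g)$. For Theorems~\ref{thm:disc} and~\ref{thm:ind} we take $r$ close to~$1$ and use a direct potential argument.

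\section{Preliminaries}

All input sets and protocols are finite, and $n\ge2$. We write $\log$ for the base-$2$ logarithm and measure information with natural logarithms. Every input of a search problem is assumed to have a solution. Deleting rows or columns of~$g$ cannot increase $\dcc(\cS\circ g^n)$, so we do this freely.

Norms are taken with respect to a probability measure, so $\|f\|_r=(\E|f|^r)^{1/r}$. Given $\theta\in(0,\frac12]$, we always write $r=1/(1-\theta)$. Thus $\|\cdot\|_r$ and $\|\cdot\|_{1/\theta}$ are dual norms. We use Pinsker's inequality, which says that $\KL(P\|P')$ is at least twice the squared statistical distance, and the bound $\KL(P\|P')\le\int(P-P')^2/P'$.

\subsection{Information complexity}\label{sec:ic}

Let $\tau$ be a randomized protocol, let $(U,V)\sim\nu$, and let $M$ be the transcript, including the public coins. The \emph{information cost} of~$\tau$ is
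\[
\IC_\nu(\tau)=I(U;M\mid V)+I(V;M\mid U).
\]
By the chain rule, it is a sum with one term for each message. We call this term the cost of the message.

\begin{fact}\label{fact:predict}
Suppose the listener predicts a distribution for a message from the listener's input and the transcript so far. The cost of the message is at most the expected divergence of its true distribution from the prediction. This in turn is at most $\E\ln(1/q)$, where $q$ is the predicted probability of the message that is sent. In particular, for $\kappa\ge1$, a bit that equals~$1$ with probability~$\alpha$ costs at most $\kappa\alpha+2e^{-\kappa}$.
\end{fact}

Let $\Phi(\nu)$ be the infimum of $\IC_\nu(\tau)$ over protocols whose transcript gives the value of~$g$ with probability~$1$ on \emph{every} input. Define $\IC_0(g)=\max_\nu\Phi(\nu)$. The maximum exists because $\Phi$ is an infimum of continuous functions.

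Let $\mu$ be a maximizer. We may assume that its marginals have full support. Indeed, the players can announce at no cost whether their inputs lie in the supports. Hence restricting~$g$ to the supports preserves $\Phi(\mu)$, and it cannot increase $\IC_0(g)$.

Any protocol~$\tau$ can be continued by a nearly optimal protocol for the posterior distribution. Therefore
\begin{equation}\label{eq:continue}
\Phi(\nu)\le\IC_\nu(\tau)+\E\,\Phi(\nu\mid M).
\end{equation}
This is the concavity property used in~\cite{BGPW13}. We need two consequences of it.

\begin{fact}\label{fact:hard}
Let $k=\IC_0(g)=\Phi(\mu)$. Let $a:\cX\to[0,\infty)$ satisfy $\E_\mu a(U)=1$, and put
\[
\nu(u,v)=a(u)\mu(u,v),\qquad \bar a(v)=\E_\mu[a(U)\mid V=v],\qquad D_0=\E_\nu\ln\frac{a(U)}{\bar a(V)}\ge0 .
\]
Suppose that on every input the protocol~$\tau$ either outputs the correct value of~$g$ or gives no output, and that under~$\nu$ it gives an output with probability at least~$\alpha$. Then $\alpha k\le D_0+\IC_\nu(\tau)$.
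\end{fact}

\begin{proof}
Under~$\mu$, let Alice send a bit that equals~$1$ with probability $s\cdot a(U)$. This costs $sD_0+O(s^2)$ as $s\to0$, and the posterior given~$1$ is~$\nu$. By~\eqref{eq:continue},
\[
k\le sD_0+O(s^2)+s\Phi(\nu)+(1-s)k,
\]
so $\Phi(\nu)\ge k-D_0$. Applying~\eqref{eq:continue} to~$\tau$ gives $\Phi(\nu)\le\IC_\nu(\tau)+(1-\alpha)k$.
\end{proof}

\begin{fact}[\cite{B12}]\label{fact:eq}
Equality of strings of any length has a zero-error protocol whose information cost is $O(1)$ under every distribution.
\end{fact}

\section{The main lemma}

This section reduces lifting to a property of one copy of~$g$. Fix distributions $\mu_X$ on~$\cX$ and $\mu_Y$ on~$\cY$ with full support.

\begin{definition}
A \emph{game of size~$T$} is a rooted tree of depth and out-degree at most~$T$, whose internal nodes belong to Alice or to Bob, together with:
\begin{itemize}
\item a cost $\gamma_\ell:\cX\to[0,\infty)$ for each leaf~$\ell$;
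\item a weight $b_h:\cY\to[0,1]$ for each node~$h$, with $b_\rt\equiv1$. At a node of Bob, the weights of the children sum to~$b_h$. At a node of Alice, each child has weight~$b_h$.
\end{itemize}
\end{definition}

One should think of $b_h(v)$ as the probability that Bob's old strategy, on input~$v$, allows the play to reach~$h$. His new strategy knows $u\in\cX$ instead of~$v$. It must keep both values of $g(u,\cdot)$ possible, unless it pays a factor~$Q$ to ask which value is required.

Formally, call $u$ \emph{open} at~$h$ if $g(u,\cdot)$ takes both values on $\{v:b_h(v)>0\}$. Write $\ell\succeq h$ if the leaf~$\ell$ is in the subtree of~$h$. For $Q\ge1$ define
\begin{align*}
\cost_h(u,v)&=\sum_{\ell\succeq h}\gamma_\ell(u)\frac{b_\ell(v)}{b_h(v)},\\
\ask_h(u)&=Q\cdot\max_{z\in\B}\ \min\{\cost_h(u,v): b_h(v)>0,\ g(u,v)=z\},
\end{align*}
where $\min\emptyset=\infty$. The \emph{value} of a leaf is $\val_\ell(u)=\gamma_\ell(u)$ if $u$ is open at~$\ell$, and $\infty$ otherwise. For an internal node~$h$, with $h'$ ranging over its children,
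\[
\val_h(u)=\begin{cases}
\min\{\ask_h(u),\ \sum_{h'}\val_{h'}(u)\}&\text{if $h$ belongs to Alice},\\
\min\{\ask_h(u),\ \min_{h'}\val_{h'}(u)\}&\text{if $h$ belongs to Bob}.
\end{cases}
\]
Note that $\val_h\le\ask_h$ at the leaves as well.

\begin{definition}
The function~$g$ is \emph{$(\theta,Q,T)$-resilient} if for every game of size~$T$ and every $a:\cX\to[0,\infty)$ with $a\le\val_\rt$,
\begin{equation}\label{eq:resilient}
\E\,a\le\sum_\ell\|\gamma_\ell\|_{1/\theta}\|b_\ell\|_r+\frac1T\|a\|_{1/\theta}.
\end{equation}
\end{definition}

\begin{lemma}[Main lemma]\label{lem:main}
Let $g$ be $(\theta,Q,T)$-resilient, and suppose that $K=Q/(2T^{2\theta})$ is at least~$1$. If $\cS\circ g^n$ has a deterministic protocol~$\Pi$ of cost~$C$ and $T\ge6(C+n)$, then $K^{\ddt(\cS)}\le2^{C+1}$.
\end{lemma}

The rest of this section proves the lemma. Put $d=\ddt(\cS)$. For a partial transcript~$\pi$ of~$\Pi$, let $X_\pi$ be the set of Alice's inputs that agree with her bits in~$\pi$, and define $Y_\pi$ likewise.

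\paragraph{The tree of histories.}
We define a tree~$\cT_0$. Each node of Bob is labelled by a partial transcript~$\pi$ and a restriction $\rho\in\{0,1,*\}^n$. The root belongs to Bob and is labelled by the empty transcript and~$*^n$. A node of Bob labelled $(\pi,\rho)$ has the following children.
\begin{enumerate}
\item A \emph{giving-up} leaf.
\item For each $j$ with $\rho_j=*$, a node of Alice called the \emph{query} of~$j$. Its two children belong to Bob, and their labels are obtained by setting $\rho_j$ to $0$ and to~$1$.
\item If Bob speaks at~$\pi$, two nodes of Bob labelled $(\pi0,\rho)$ and $(\pi1,\rho)$. If Alice speaks at~$\pi$, one node of Alice with these two nodes as its children. If $\pi$ is complete, a \emph{halting} leaf labelled $(\pi,\rho)$.
\end{enumerate}
Different paths lead to different nodes, even when the labels agree. The depth and out-degree are at most~$T$. A leaf reached after $q$ queries has \emph{price} $K^q$ if it is halting, and $K^{q+d}$ if it is giving-up. Let $\cT_i$ be the subtree in which the coordinates $1,\dots,i$ are never queried.

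\paragraph{Strategies.}
Give $\Omega_i=\cY^i\times\cX^{n-i}$ the product of the distributions $\mu_Y$ and~$\mu_X$, and let $w=(y_{\le i},x_{>i})\in\Omega_i$. A halting leaf $(\pi,\rho)$ of~$\cT_i$ is \emph{valid} for~$w$ if for all $z_{>i}$ consistent with~$\rho$ there is $y_{>i}$ such that
\[
(y_{\le i},y_{>i})\in Y_\pi\qquad\text{and}\qquad g(x_j,y_j)=z_j\ \text{ for all }j>i.
\]
Giving-up leaves are always valid.

A \emph{plan} is a subtree that contains the root, exactly one child of each of its nodes of Bob, and both children of each of its nodes of Alice. It is valid for~$w$ if all its leaves are. A \emph{level-$i$ strategy} assigns to every $w\in\Omega_i$ a distribution over the plans in~$\cT_i$ that are valid for~$w$. Let $b_h(w)$ be the probability that the plan contains~$h$, and define
\[
\Gamma_i=\min_{\text{level-$i$ strategies}}\ \sum_{\ell}\price(\ell)\cdot\|b_\ell\|_r .
\]

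\begin{proposition}\label{prop:ends}
$\Gamma_n\le2^C$ and $\Gamma_0\ge K^d$.
\end{proposition}

\begin{proposition}\label{prop:step}
$\Gamma_{i-1}\le(1+1/T)\,\Gamma_i+K^d/T$ for every $i\in[n]$.
\end{proposition}

\begin{proof}[Proof of Lemma~\ref{lem:main} from Propositions~\ref{prop:ends} and~\ref{prop:step}]
Since $n/T\le1/6$, the propositions give $K^d\le e^{1/6}(2^C+K^d/6)$. Hence $K^d\le2^{C+1}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:ends}}

At level~$n$, Bob knows~$y$ and can follow~$\Pi$. This strategy uses at most $2^C$ leaves, each of price~$1$.

At level~$0$, fix $x$ and a plan that is valid for~$x$. Suppose the plan has no giving-up leaf and makes fewer than~$d$ queries on every path. Resolving Alice's bits according to~$x$ turns it into a decision tree of depth less than~$d$. On input~$z$, this tree reaches a halting leaf $(\pi,\rho)$ with $x\in X_\pi$ and $\rho$ consistent with~$z$. By validity, some $y\in Y_\pi$ has $g^n(x,y)=z$, so the output of~$\pi$ solves~$\cS$ on~$z$. This contradicts the definition of~$d$.

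Hence every valid plan has a leaf of price at least~$K^d$. The bound follows because $\|b_\ell\|_r\ge\E\,b_\ell$.\qed

\subsection{Proof of Proposition~\ref{prop:step}}

Write the points of $\Omega_{i-1}$ as $(e,u)$ and those of~$\Omega_i$ as $(e,v)$, where $e=(y_{<i},x_{>i})$, $u=x_i$ and $v=y_i$. By duality of norms and the minimax theorem, there are functions $\eta_\ell\ge0$ on~$\Omega_{i-1}$, one for each leaf of~$\cT_{i-1}$, such that $\|\eta_\ell\|_{1/\theta}\le\price(\ell)$ and
\[
\Gamma_{i-1}=\E\,a,\qquad\text{where}\quad a(e,u)=\min_{P\text{ valid for }(e,u)}\ \sum_{\ell\in P}\eta_\ell(e,u).
\]
Giving up immediately is a valid plan, so $\|a\|_{1/\theta}\le K^d$.

Let $\ell$ be a leaf of~$\cT_i$. A \emph{copy} of~$\ell$ is a leaf of~$\cT_{i-1}$ whose path is obtained from the path to~$\ell$ by inserting a query of~$i$, and an answer, at one of the nodes of Bob. There are at most $2(C+n+1)\le T$ copies, each of price $K\cdot\price(\ell)$. Define
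\[
\gamma_\ell=\max\Big\{\eta_\ell,\ \frac2Q\max_{\ell'\text{ a copy of }\ell}\eta_{\ell'}\Big\}.
\]
Since $(2K/Q)^{1/\theta}=T^{-2}$, we have $\E\gamma_\ell^{1/\theta}\le(1+1/T)\,\price(\ell)^{1/\theta}$. In particular,
\begin{equation}\label{eq:merge}
\|\gamma_\ell\|_{1/\theta}\le(1+1/T)\,\price(\ell).
\end{equation}
Let the functions $b_h$ come from an optimal level-$i$ strategy. For each fixed~$e$, the tree~$\cT_i$ with costs $\gamma_\ell(e,\cdot)$ and weights $b_h(e,\cdot)$ is a game of size~$T$.

\begin{claim}
In this game, $a(e,u)\le\val_\rt(u)$ for every~$u$.
\end{claim}

\begin{proof}
Assume the value is finite. Starting at the root, follow the choices that attain the minima in its definition. This gives a partial plan in~$\cT_i$. Each of its branches ends either at a leaf where $u$ is open, or at an internal node where $\ask$ is chosen.

A leaf~$\ell$ of the first kind is valid for some $(e,v_0)$ and $(e,v_1)$ with $g(u,v_z)=z$. Hence it is valid for $(e,u)$. It contributes $\eta_\ell(e,u)\le\val_\ell(u)$.

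Now let $h$ be a node of the second kind. Let $h^*=h$ if $h$ belongs to Bob. Otherwise let $h^*$ be the parent of~$h$, which belongs to Bob. For each $z$, let $v_z$ attain the minimum in $\ask_h(u)$. Consider the random plan for $(e,v_z)$, conditioned on containing~$h$. The expected sum of $\gamma_\ell(e,u)$ over its leaves below~$h$ is $\cost_h(u,v_z)$. Choose such a plan~$P_z$ for which the sum is at most this expectation.

At~$h^*$ we query~$i$, and on answer~$z$ we continue as $P_z$ does from~$h^*$. The resulting leaves are copies, with answer~$z$, of leaves that are valid for $(e,v_z)$. They are therefore valid for $(e,u)$. Their total contribution is at most $\frac Q2\sum_z\cost_h(u,v_z)\le\ask_h(u)$.
\end{proof}

Apply~\eqref{eq:resilient} for each~$e$ and average over~$e$. By H\"older's inequality and~\eqref{eq:merge},
\[
\Gamma_{i-1}\le\sum_\ell\|\gamma_\ell\|_{1/\theta}\|b_\ell\|_r+\frac1T\|a\|_{1/\theta}\le\Big(1+\frac1T\Big)\Gamma_i+\frac{K^d}T .
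\]
This proves the proposition.\qed

\section{The lifting theorem for information complexity}

In this section $\mu$ is a maximizer of~$\Phi$, and $\mu_X,\mu_Y$ are its marginals.

\begin{proposition}\label{prop:ic}
There is a constant~$c_0$ such that if $T\ge c_0$ is an integer and $\IC_0(g)\ge c_0\ln T$, then $g$ is $(\frac12,T^2,T)$-resilient.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Proposition~\ref{prop:ic}]
Let $T=\lfloor e^{\IC_0(g)/c_0}\rfloor$ and $C=\dcc(\cS\circ g^n)$. If $C\ge n\ln T$, we are done because $\ddt(\cS)\le n$. Otherwise $T\ge6(C+n)$, provided that $c$ is large enough. Lemma~\ref{lem:main} then gives $(T/2)^{\ddt(\cS)}\le2^{C+1}$.
\end{proof}

To prove Proposition~\ref{prop:ic}, suppose that some game and some function~$a$ violate~\eqref{eq:resilient}. Scale $a$ and the costs so that $\E\,a=1$, and put $W_h=\sum_{\ell\succeq h}\|\gamma_\ell\|_2\|b_\ell\|_2$. Since $\|a\|_2\ge1$, the violation implies
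\begin{equation}\label{eq:violation}
W_\rt<1-1/T\qquad\text{and}\qquad\|a\|_2<T .
\end{equation}
Let $\nu$ and $D_0$ be as in Fact~\ref{fact:hard}, and let $\kappa=\lceil20\ln T\rceil$. We call a quantity \emph{negligible} if it is $O(T^{-10})$. We will show that $\IC_0(g)=O(\kappa)$, which is a contradiction when $c_0$ is large.

\subsection{From the game to a protocol}

Define $a_h\le\val_h$ from the root down, starting with $a_\rt=a$. At a node of Bob, every child receives~$a_h$. At a node of Alice, split $a_h=\sum_{h'}a_{h'}$ with $0\le a_{h'}\le\val_{h'}$. Both steps are possible by the definition of the value.

Let $\tau$ be the protocol in which Alice moves from $h$ to~$h'$ with probability $a_{h'}(u)/a_h(u)$, and Bob with probability $b_{h'}(v)/b_h(v)$. If $a_h(u)=0$, Alice moves arbitrarily. Run~$\tau$ on $(U,V)\sim\nu$. The probability of having input $(u,v)$ and visiting~$h$ is $\mu(u,v)a_h(u)b_h(v)$. The marginals of this measure are
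\[
m_h(u)=\mu_X(u)a_h(u)\bar b_h(u),\qquad m'_h(v)=\mu_Y(v)b_h(v)\bar a_h(v),
\]
where $\bar b_h(u)=\E_\mu[b_h(V)\mid U=u]$ and $\bar a_h(v)=\E_\mu[a_h(U)\mid V=v]$. Where these marginals are positive, define
\[
\chi_h(u)=\tfrac12\ln\frac{a_h(u)}{\bar b_h(u)},\qquad
\psi_h(v)=\tfrac12\ln\frac{b_h(v)}{\bar a_h(v)},\qquad
\iota_h(u,v)=\chi_h(u)+\psi_h(v).
\]
The quantity $\iota_h$ measures how much the players have learned about each other's inputs. Let $\lambda\ge0$ be any measure on pairs whose marginals are at most $m_h$ and~$m'_h$. For all functions $\gamma,b\ge0$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cs}
\sum_{u,v}\lambda(u,v)\,e^{\iota_h(u,v)}\frac{\gamma(u)b(v)}{a_h(u)b_h(v)}
=\sum_{u,v}\lambda(u,v)\frac{\gamma(u)}{\sqrt{a_h(u)\bar b_h(u)}}\cdot\frac{b(v)}{\sqrt{b_h(v)\bar a_h(v)}}
\le\|\gamma\|_2\|b\|_2 .
\end{equation}
We first deduce that a large value of~$\iota_h$ certifies the value of~$g$.

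\begin{claim}\label{clm:cert}
For each node~$h$ there are a function $z_h:\cX\to\B$ and sets of \emph{exceptional} rows and columns with the following properties. If $u$ and $v$ are not exceptional at~$h$, then $\iota_h(u,v)$ is defined, and $\iota_h(u,v)\ge\kappa$ implies $g(u,v)\ne z_h(u)$. The probability that $\tau$ visits a node at which $U$ or $V$ is exceptional is negligible.
\end{claim}

\begin{proof}
Let $z_h(u)$ attain the maximum in $\ask_h(u)$. Since $a_h\le\ask_h$, every~$v$ with $g(u,v)=z_h(u)$ satisfies
\[
a_h(u)b_h(v)\le T^2\sum_{\ell\succeq h}\gamma_\ell(u)b_\ell(v).
\]
Consider the bipartite graph of pairs with $\iota_h(u,v)\ge\kappa$ and $g(u,v)=z_h(u)$. By~\eqref{eq:cs}, every measure on its edges with marginals at most $m_h$ and $m'_h$ has total mass at most $T^2e^{-\kappa}W_h$. By the max-flow min-cut theorem, the graph has a vertex cover of at most this weight with respect to $m_h$ and~$m'_h$.

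Declare exceptional the vertices of this cover and all vertices of weight zero. The probability in the claim is at most $T^2e^{-\kappa}\sum_hW_h\le T^2(T+1)e^{-\kappa}$.
\end{proof}

Let $h_0,\dots,h_T$ be the nodes visited by~$\tau$, repeating the leaf if necessary, and put $\iota_t=\iota_{h_t}(U,V)$. Let $P_t$ be the distribution of $h_{t+1}$ given $h_t$ and the input of the player who moves. Let $P'_t$ be its distribution given $h_t$ and the input of the listener, and put $d_t=\KL(P_t\|P'_t)$. The definitions give
\begin{equation}\label{eq:incr}
2\,\E\iota_0=D_0,\qquad \iota_{t+1}-\iota_t=\tfrac12\ln\frac{P_t(h_{t+1})}{P'_t(h_{t+1})}.
\end{equation}
Let $J$ be the largest of $\iota_0$ and these increments. Call a run \emph{high} if $\iota_t\ge3\kappa$ for some~$t$. Let $\sigma$ be the first such~$t$, or $T$ if there is none. Call a run \emph{bad} if one of the following holds:
\begin{itemize}
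\item $J>\kappa$;
\item the run is high and $\iota_t<2\kappa$ for some $t>\sigma$;
\item $U$ or $V$ is exceptional at some visited node.
\end{itemize}
Finally, let $\alpha$ be the probability that $U$ is not open at the leaf~$h_T$.

\begin{claim}\label{clm:cheap}
Bad runs have negligible probability, $\Pr[\text{high}]\le2\alpha$, and
\[
D_0+\E\sum_{t<\sigma}d_t+\frac1T\le10\kappa\alpha .
\]
\end{claim}

\begin{proof}
Inequality~\eqref{eq:cs} at the root, with $\gamma=a$ and $b=1$, gives $\E e^{\iota_0}\le\|a\|_2<T$. Since the out-degree is at most~$T$, we also have $\E e^{\iota_{t+1}-\iota_t}\le\E[1/P'_t(h_{t+1})]\le T$. Hence $\E e^J\le T(T+1)$, so both $\Pr[J>\kappa]$ and $\E(J-\kappa)_+$ are negligible.

Given $(U,V)$, the sequence $e^{-\iota_t}$ is a supermartingale, because $\sum_h\sqrt{P_t(h)P'_t(h)}\le1$. By the maximal inequality, the second kind of bad run has probability at most~$e^{-\kappa}$. Claim~\ref{clm:cert} handles the third kind.

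If $u$ is open at a leaf~$\ell$, then $a_\ell(u)\le\gamma_\ell(u)$. Applying~\eqref{eq:cs} at every leaf and summing, we get
\begin{equation}\label{eq:open}
\E\big[e^{\iota_T}\cdot\one[U\text{ is open at }h_T]\big]\le W_\rt<1-1/T .
\end{equation}
Let $G$ be the event that the run is high or $U$ is not open at~$h_T$. A high run that is not bad has $\iota_T\ge2\kappa$. By~\eqref{eq:open}, $\Pr[G]$ therefore exceeds~$\alpha$ by a negligible amount.

Outside~$G$ we have $\iota_\sigma=\iota_T\le e^{\iota_T}-1$. On~$G$ we have $\iota_\sigma\le4\kappa+(J-\kappa)_+$. Using~\eqref{eq:open} again,
\[
\E\iota_\sigma\le(\Pr[G]-1/T)+4\kappa\Pr[G]+\E(J-\kappa)_+\le5\kappa\alpha-\frac1{2T}.
\]
By~\eqref{eq:incr}, $2\,\E\iota_\sigma=D_0+\E\sum_{t<\sigma}d_t$, which proves the inequality in the claim. In particular $\alpha\ge1/(10\kappa T)$, and so $\Pr[G]\le2\alpha$.
\end{proof}

If $U$ is not open at the leaf, then Alice knows $g(U,V)$. Thus $\tau$ determines~$g$ with probability~$\alpha$, and it spends only $O(\kappa\alpha)$ information before time~$\sigma$. However, the players do not know~$\sigma$. We now modify the protocol so that it stops soon after this time.

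\subsection{Construction of the stopping protocol}

The new protocol~$\tau'$ has three ingredients. The use of noisy bits follows~\cite{BBCR10}, and the probe is adapted from~\cite{BW15}.

\paragraph{Slow moves.}
Encode each move by $\lceil\log T\rceil$ bits. Before announcing the move, the mover sends $O(\kappa)$ copies of each bit, each flipped independently with probability~$1/3$. We use enough copies that majority decoding recovers the move except with probability~$e^{-\kappa}$. Each noisy bit, and then the move itself, is drawn from its conditional distribution given the mover's input, the current node, and the earlier noisy bits of this move.

Consider a noisy bit of move~$t$. Let $p$ be its conditional probability of being~$1$ when the move is distributed as~$P_t$, and let $q$ be the same probability for~$P'_t$. The mover knows~$p$, the listener knows~$q$, and both lie in $[\frac13,\frac23]$. (Where $P'_t$ is undefined, we choose it arbitrarily.) The divergence of the corresponding bits satisfies
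\begin{equation}\label{eq:bit}
2(p-q)^2\le\KL(p\|q)\le5(p-q)^2 .
\end{equation}
By the chain rule and data processing, given $(U,V,h_t)$, the expected sum of $\KL(p\|q)$ over the noisy bits of move~$t$ is at most~$d_t$.

\paragraph{Probes.}
In a probe, the mover draws $\xi\in[0,1]$ with density
\[
f_p(\xi)=|\xi-p|/Z_p,\qquad Z_p=\tfrac12\big(p^2+(1-p)^2\big)\in[\tfrac14,\tfrac5{18}].
\]
The mover sends $\xi$ and the sign of $\xi-p$. The listener announces an \emph{alarm} if this sign differs from that of $\xi-q$. An alarm has probability $(p-q)^2/(2Z_p)$, which lies between $(p-q)^2$ and $2(p-q)^2$. To keep the protocol finite, we cut $[0,1]$ at all possible values of~$q$ and send only the interval that contains~$\xi$.

\paragraph{Tests.}
In a test at a node~$h$, the players first announce whether their inputs are exceptional. If either is, the test fails. Otherwise Alice sends $\lfloor\chi_h(u)\rfloor$ modulo $T\kappa+1$. Bob replies with the unique $j\in\{\kappa,\dots,(T+1)\kappa\}$ that is congruent to $\lfloor\chi_h(u)\rfloor+\lfloor\psi_h(v)\rfloor$. They use Fact~\ref{fact:eq} to check whether
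\[
\lfloor\chi_h(u)\rfloor=j-\lfloor\psi_h(v)\rfloor .
\]
If so, the test succeeds and Alice announces the output $1-z_h(u)$.

Success implies $\iota_h(u,v)\ge\kappa$, so by Claim~\ref{clm:cert} the output is correct on every input. The test succeeds whenever neither input is exceptional and $2\kappa\le\iota_h(u,v)\le(T+1)\kappa$. Its information cost is $O(\kappa)$ under every distribution.

\paragraph{The protocol.}
The protocol~$\tau'$ runs~$\tau$ with slow moves. Before each noisy bit, the players run a probe with probability $1/\kappa$, using a public coin. If there is an alarm, the mover skips the remaining noisy bits and announces the move, drawn from its conditional distribution. The players then run a test at the new node, and they stop if it succeeds. If they reach the end of~$\tau$ without stopping, Alice announces whether her input is open. If it is not, she announces the value of~$g$.

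Given the inputs and the noisy bits sent so far, the probes are independent of the move. Hence they do not change the distribution of the moves, and we may regard a run of~$\tau'$ as a run of~$\tau$ that is cut short. In particular, $\tau'$ gives an output with probability at least~$\alpha$, and it never errs.

\subsection{Information cost of the stopping protocol}

Let $N$ be the expected number of alarms. Let $\Sigma$ be the expected sum of $(p-q)^2$ over the noisy bits that the protocol reaches. Then $\Sigma\le\kappa N$.

By~\eqref{eq:bit} and Claim~\ref{clm:cheap}, the expected number of alarms in the moves $t<\sigma$ is at most $\frac1\kappa\E\sum_{t<\sigma}d_t\le10\alpha$. Later alarms occur only in high runs. Unless the run is bad, the first of them leads to a successful test. Each move has at most one alarm, so
\[
N\le10\alpha+\Pr[\text{high}]+T\Pr[\text{bad}]=O(\alpha).
\]
We now bound the cost of each kind of message using Fact~\ref{fact:predict}. We omit negligible terms; note that a run has only $O(T\kappa^2)$ noisy bits.
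\begin{itemize}
\item The noisy bits cost at most $5\Sigma$, by~\eqref{eq:bit}.
\item For a point~$\xi$, the listener predicts the density $f=(1-e^{-\kappa})f_q+e^{-\kappa}$. We have $f(\xi)\ge|\xi-q|+e^{-\kappa}$ and $|f_p-f|=O(|p-q|+e^{-\kappa})$. Hence
\[
\KL(f_p\|f)\le\int_0^1\frac{(f_p-f)^2}{f}=O\big(\kappa\,((p-q)^2+e^{-2\kappa})\big).
\]
Since probes are run with probability $1/\kappa$, these messages cost $O(\Sigma)$ in total.
\item From the listener's point of view, the sign sent in a probe is equivalent to the bit that indicates an alarm. The signs and the alarm bits therefore cost at most $2\kappa N$.
\item The moves announced after an alarm, and the tests, cost $O(\kappa N)$.
\item For a move announced without an alarm, the listener assigns probability at least $1-e^{-\kappa}$ to the majority decoding and at least $e^{-\kappa}/T$ to every move. The total cost is $O(T\kappa e^{-\kappa})$, which is negligible.
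\item Alice's final announcements cost $O(\kappa\alpha)$.
\end{itemize}
The negligible terms add up to at most $1/T\le10\kappa\alpha$. Thus $\IC_\nu(\tau')=O(\kappa\alpha)$. By Fact~\ref{fact:hard} and Claim~\ref{clm:cheap},
\[
\alpha\cdot\IC_0(g)\le D_0+\IC_\nu(\tau')=O(\kappa\alpha).
\]
Since $\alpha>0$, we get $\IC_0(g)=O(\kappa)$. This proves Proposition~\ref{prop:ic}.\qed

\section{The lifting theorem for inverse logarithmic discrepancy}

In this section we prove Theorems~\ref{thm:disc} and~\ref{thm:ind}. A \emph{density} is a function $f:\cY\to[0,\infty)$ with $\E f=1$ under~$\mu_Y$. Write
\[
\KL(f)=\E[f\ln f],\qquad\beta_u(f)=\E_v[(f(v)-1)\,g(u,v)].
\]
Thus $\beta_u(f)$ is the change in the probability that $g(u,v)=1$ when $v$ is drawn according to~$f$.

\begin{definition}
The function~$g$ is \emph{$(\varepsilon,T)$-stable} if $\frac38\le\E_v\,g(u,v)\le\frac58$ for every~$u$, and every density $f\le T^{205}$ satisfies
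\[
\E_u\,\beta_u(f)^2\le\varepsilon\,(\KL(f)+T^{-3}).
\]
\end{definition}

\begin{proposition}\label{prop:stable}
There is a constant~$Q_0$ such that the following holds. Let $g$ be $(\varepsilon,T)$-stable, where $T\ge\max\{2,1/\varepsilon\}$ and $Q=(256\,\varepsilon\ln T)^{-1/2}\ge Q_0$. Define $\theta$ by $T^\theta=Q^{1/100}$. Then $g$ is $(\theta,Q,T)$-resilient.
\end{proposition}

\begin{corollary}\label{cor:stable}
There is a constant~$c_1$ such that if $\varepsilon\le1/(c_1\log n)$ and $g$ is $(\varepsilon,T)$-stable for $T=\lceil n/\varepsilon\rceil^2$, then $\dcc(\cS\circ g^n)=\Omega\big(\ddt(\cS)\log\frac1{\varepsilon\log n}\big)$.
\end{corollary}

\begin{proof}
We may assume that $C=\dcc(\cS\circ g^n)$ is less than $n\log(1/\varepsilon)$, and then $T\ge6(C+n)$. With $s=1/(\varepsilon\log n)$, we have $Q^2=\Omega(s/\log s)$. Apply Proposition~\ref{prop:stable} and Lemma~\ref{lem:main}, where $K=Q^{0.98}/2$.
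\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ind}]
Use the uniform distributions. Subadditivity of entropy and Pinsker's inequality give $\KL(f)\ge2\sum_{u=1}^m\beta_u(f)^2$ for every density~$f$. Hence $\Ind_m$ is $(1/m,T)$-stable for every~$T$, and Corollary~\ref{cor:stable} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
Put $\zeta=(\varepsilon/n)^c$ and $T=\lceil n/(2\varepsilon)\rceil^2\le(n/\varepsilon)^2$. We apply the hypothesis to the level sets of a function $F\ge0$, splitting the rows by sign. Integrating gives
\[
\E_u\big|\E_v(-1)^{g(u,v)}F(v)\big|\le2\varepsilon\,\E F+2\zeta\max F .
\]
Let $f\le T^{205}$ be a density, and let $s$ be the common mean of $(f-1)_+$ and $(1-f)_+$. Applying the last inequality to these two functions gives $\E_u|\beta_u(f)|\le2\varepsilon s+2\zeta T^{205}$. Since $|\beta_u(f)|\le s\le1$ and $2s^2\le\KL(f)$,
\[
\E_u\,\beta_u(f)^2\le\varepsilon\,\KL(f)+2\zeta T^{205}\le\varepsilon\,(\KL(f)+T^{-3})
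\]
for $c\ge417$.

Taking $F=1$ shows that the rows with $\E_vg(u,v)\notin[\frac38,\frac58]$ have measure at most $16\varepsilon\le\frac12$. Delete them, along with all inputs of measure zero. What remains is $(2\varepsilon,T)$-stable, and Corollary~\ref{cor:stable} applies.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:stable}}

Put $\delta=T^{-5}$, so that $\delta^\theta=Q^{-0.05}$. For large~$Q_0$ we have $\theta\ge1/\ln T$, and hence
\begin{equation}\label{eq:params}
Q^2\le T\qquad\text{and}\qquad Q^2\le\frac{\theta}{256\varepsilon}.
\end{equation}
Fix a game of size~$T$. For $A\subseteq\cX$, and for $f\ge0$ supported on $\{b_h>0\}$, define
\[
R_h(A)=\sum_{u\in A}\mu_X(u)\val_h(u),\qquad
W_h(f)=\sum_{\ell\succeq h}\|\gamma_\ell\|_{1/\theta}\,\|f\,b_\ell/b_h\|_r .
\]
Call $u$ \emph{balanced} for a density~$f$ if $|\beta_u(f)|\le\frac18$. In that case each value of $g(u,\cdot)$ has probability at least~$\frac14$ under~$f$, so $\ask_h(u)\le4Q\,\E_{v\sim f}\cost_h(u,v)$.

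Suppose that all of~$A$ is balanced for~$f$, and that the support of~$f$ has measure at most~$s$. Two applications of H\"older's inequality give
\begin{equation}\label{eq:ask}
R_h(A)\le4Q\sum_{\ell\succeq h}\E[\one_A\gamma_\ell]\cdot\|f\,b_\ell/b_h\|_1\le4Q\,\mu_X(A)^{1-\theta}s^\theta\,W_h(f).
\end{equation}
Asking is thus cheap if few rows ask, or if $f$ has small support. We pay for the rows that ask with the potential
\[
\phi(f,A)=\frac1{4\varepsilon}\sum_{u\notin A}\mu_X(u)\beta_u(f)^2 .
\]
It is convex in~$f$. By stability, it is at most $\frac14(\KL(f)+T^{-3})$ whenever $f\le T^{205}$.

\begin{claim}\label{clm:potential}
Let $h$ be a node whose subtree has depth at most~$t$. Let $f\le T^{200}$ be a density supported on $\{b_h>0\}$, and suppose that all of~$A$ is balanced for~$f$. Then
\[
R_h(A)\le e^{3(t+1)/T^3}\,e^{-\theta\phi(f,A)}\,W_h(f).
\]
\end{claim}

Applying the claim at the root, with $f=1$ and $A=\cX$, gives $(1-1/T)\,\E\val_\rt\le W_\rt(1)$. This implies~\eqref{eq:resilient}, because $\E\,a\le\|a\|_{1/\theta}$. It remains to prove the claim.

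\begin{proof}[Proof of Claim~\ref{clm:potential}]
We use induction on~$t$. At a leaf, every $u\in A$ is open, so $R_h(A)\le W_h(f)/\|f\|_r$. Jensen's inequality gives $\ln\|f\|_r\ge\theta\,\KL(f)\ge\theta\phi(f,A)-T^{-3}$, which suffices. At a node of Alice, we add the inequalities for the children.

Let $h$ belong to Bob, and write $W=W_h(f)$. For each child~$h'$, let $F_{h'}=f\,b_{h'}/b_h$. These functions sum to~$f$, and $\sum_{h'}W_{h'}(F_{h'})=W$. Split each $F_{h'}$ into a \emph{light} part, where it is at most $T^{195}$, and a \emph{heavy} part, where it is larger. Discard the parts whose mean is less than~$\delta$.

Write the remaining parts as $w_jf_j$, where $f_j$ is a density at the child~$h_j$, and put $W_j=W_{h_j}(f_j)$. Their total mass $w=\sum_jw_j$ is at least $1-2T\delta$. A light part has $f_j\le T^{200}$. A heavy part has $f_j\le T^{205}$, and its support has measure at most $T^{-195}$.

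For functions $F',F''$ with disjoint supports, H\"older's inequality gives
\[
(1-\delta)^\theta\|F'\|_r+\delta^\theta\|F''\|_r\le\|F'+F''\|_r .
\]
Setting $\lambda_j=1-\delta$ for light parts and $\lambda_j=Q^{-0.05}$ for heavy parts, we obtain
\begin{equation}\label{eq:split}
\sum_jw_j\lambda_jW_j\le W .
\end{equation}

Let $A_j$ be the set of rows in~$A$ that are balanced for~$f_j$. Put $\alpha_j=\mu_X(A\setminus A_j)$ and $\phi_j=\phi(f_j,A_j)$. The definition of balance, and the bound $\KL(f_j)\le205\ln T$, give
\begin{equation}\label{eq:phi}
\phi_j\ge\phi(f_j,A)+\frac{\alpha_j}{256\varepsilon}\qquad\text{and}\qquad e^{\theta\phi_j}\le2Q^{0.52}.
\end{equation}
For every~$j$ we have $R_h(A)\le R_h(A\setminus A_j)+R_{h_j}(A_j)$. We bound these terms as follows.
\begin{itemize}
\item The rows of $A\setminus A_j$ are balanced for~$f$. Since $\alpha_j^{1-\theta}\le\delta^{-\theta}(\alpha_j+\delta)$, inequalities \eqref{eq:ask} and~\eqref{eq:phi} give
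\[
R_h(A\setminus A_j)\le4Q^{1.05}(\alpha_j+\delta)W\le e^{-\theta\phi_j}Q^2(\alpha_j+\delta)W .
\]
\item If part~$j$ is light, the induction hypothesis gives $R_{h_j}(A_j)\le e^{3t/T^3}e^{-\theta\phi_j}W_j$.
\item If part~$j$ is heavy, \eqref{eq:ask} and~\eqref{eq:phi} give $R_{h_j}(A_j)\le4Q^{-0.95}W_j\le e^{-\theta\phi_j}\lambda_jW_j$.
\end{itemize}
Hence, for every~$j$,
\[
R_h(A)\le\frac{e^{3t/T^3}}{1-\delta}\,e^{-\theta\phi_j}\big(\lambda_jW_j+Q^2(\alpha_j+\delta)W\big).
\]
Take the geometric mean of these bounds with weights $w_j/w$. Let $\bar\phi$, $\bar\alpha$ and $\bar f$ be the arithmetic means of $\phi_j$, $\alpha_j$ and $f_j$ with the same weights. The AM--GM inequality, \eqref{eq:split} and $Q^2\delta\le T^{-3}$ yield
\[
R_h(A)\le\frac{e^{3t/T^3}}{(1-\delta)w}\,\exp\big(-\theta\bar\phi+Q^2\bar\alpha+T^{-3}\big)\,W .
\]
We have $|\beta_u(\bar f)-\beta_u(f)|\le1-w\le2T\delta$ for every~$u$, so $\phi(\bar f,A)\ge\phi(f,A)-T\delta/\varepsilon\ge\phi(f,A)-T^{-3}$. By convexity, \eqref{eq:phi} and~\eqref{eq:params},
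\[
\theta\bar\phi\ge\theta\phi(f,A)-T^{-3}+Q^2\bar\alpha .
\]
Substituting this, and using $1/((1-\delta)w)\le e^{1/T^3}$, completes the induction.
\end{proof}

\end{document}
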